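\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ci}{C^{\infty}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\bB}{\bar B}
\newcommand{\tM}{\tilde M}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}

\title[Anosov diffeomorphisms with Loewner stable leaves]
{Anosov diffeomorphisms with Loewner stable leaves are algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}


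\begin{abstract}
We show that an Anosov diffeomorphism of an arbitrary closed manifold is topologically conjugate to an infranilmanifold automorphism if its stable leaves are locally quasisymmetric to a Loewner space, for instance to a Carnot group. We assume neither transitivity nor pinching, and nothing about the unstable direction. We also show that every Anosov diffeomorphism has an infinite product region.
\end{abstract}

\maketitle

\section{Introduction}

Every known Anosov diffeomorphism comes from a nilpotent Lie group, and much of the rigidity theory of hyperbolic actions takes this algebraic model as given. Fisher, Kalinin and Spatzier proved that an Anosov $\Z^k$ action on a nilmanifold with an Anosov element in each Weyl chamber is smoothly conjugate to its linearization, first in the semisimple totally non-symplectic case \cite{FKS1} and then for general higher rank linearizations \cite{FKS2}. Rodriguez Hertz and Wang showed that one Anosov element is enough \cite{RHW}. The classification conjecture of Katok and Spatzier asks for the same conclusion on an arbitrary manifold, see \cite{SV} for the case of Cartan actions. For $\Z^k$ actions the missing step is thus topological, and it belongs to a much older problem about a single map \cite{Sm,Fr}.
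\vspace{1em}

{\sl Franks--Smale Conjecture: Every Anosov diffeomorphism of a closed connected manifold is topologically conjugate to an automorphism of an infranilmanifold.}
\vspace{1em}

We allow automorphisms to be affine, and we call a diffeomorphism with this property {\em algebraic}. Franks and Manning proved the conjecture on infranilmanifolds \cite{Fr,M}. For an unknown manifold there are three classical kinds of results. Franks and Newhouse treated one-dimensional stable leaves \cite{Fr,Ne}. Brin and Manning treated pinched spectrum \cite{BM}, and Nekrashevych extended their theorem to Smale spaces \cite{Nek}. Pinching means that the ratios of the smallest to the largest exponent on the stable and on the unstable side add up to more than one. The third kind assumes an invariant geometric structure. Benoist and Labourie assume a smooth splitting and a connection \cite{BL}. Kalinin and Sadovskaya \cite{KaSa} and Fang \cite{Fa} assume uniform quasiconformality on both distributions. Ghys treated transitive holomorphic maps of complex codimension one \cite{Gh}, see also \cite{Zh}.

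In this paper we replace conditions on the derivative by a condition on the metric geometry of the stable leaves. If $x$ and $y$ lie on one stable leaf, let $n(x,y)\in\Z$ be the first time at which their orbits come within distance one along the leaf. For suitable $\lambda>1$ the function $\lambda^{n(x,y)}$ is comparable to a metric $d^s$, the {\em dynamical metric}. It plays the role of a visual metric on the boundary of a hyperbolic group. Its quasisymmetry class depends only on the topological conjugacy class of the diffeomorphism.

{\em Loewner spaces} were introduced by Heinonen and Koskela as the natural setting for quasiconformal analysis \cite{HK}. Roughly, they are metric spaces of some Hausdorff dimension $Q>1$ in which any two continua are joined by a rich family of curves. They include Riemannian manifolds and Carnot groups of dimension at least two, as well as many fractal spaces. We say that an Anosov diffeomorphism has {\em Loewner stable leaves} if, for some $Q$, every point has a neighborhood in its stable leaf on which $d^s$ is quasisymmetric to a locally $Q$-Loewner metric. Precise definitions are in Section \ref{preliminaries}. The Loewner metric need not be invariant, homogeneous, or related to the smooth structure. By structural stability the condition is $C^1$-open.

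Our main result proves the conjecture for this class.

\begin{theorem}\label{main}
Let $f$ be an Anosov diffeomorphism of a closed connected manifold $M$. If $f$ has Loewner stable leaves, then $f$ is topologically conjugate to an automorphism of an infranilmanifold. In particular $f$ is transitive.
\end{theorem}

The proof uses only a local form of the weaker combinatorial Loewner property of Bourdon and Kleiner \cite{BoKl}. The theorem applies to nilmanifolds of every nilpotency step, whose spectra are far from pinched, see Example \ref{carnotexample}. It may be compared with the work of Bonk and Kleiner \cite{BK}, where a Loewner metric on the boundary sphere forces a hyperbolic group to be Kleinian. For transitive maps the hypothesis needs to be checked at one place only.

\begin{corollary}\label{onepiece}
Let $f$ be a transitive Anosov diffeomorphism of a closed connected manifold. If some nonempty open subset of some stable leaf is quasisymmetric to a locally $Q$-Loewner space, then $f$ is algebraic.
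\end{corollary}

The hypothesis can also be verified from the derivative. Call a subbundle $\cH\subset E^s$ {\em horizontal} if it is smooth along stable leaves, with derivatives of all orders continuous on $M$, and its iterated brackets span subbundles of constant rank which eventually fill $E^s$. Such bundles were used for local rigidity by Connell, Nguyen and Spatzier \cite{CNS}.

\begin{corollary}\label{carnot}
Let $f$ be a $\ci$ Anosov diffeomorphism of a closed connected manifold. Suppose that $f$ preserves a horizontal subbundle $\cH\subset E^s$ and that $\|Df^n|_{\cH_x}\|\cdot\|(Df^n|_{\cH_x})^{-1}\|$ is bounded in $x$ and $n$. Then $f$ is algebraic.
\end{corollary}

Together with \cite{RHW} we obtain global rigidity on arbitrary manifolds from a hypothesis on one element of the action.

\begin{corollary}\label{higherrank}
Let $\alpha$ be a $\ci$ action of $\Z^k$ on a closed connected manifold. Suppose that one element is Anosov and has Loewner stable leaves. Then $\alpha$ is topologically conjugate to an affine action on an infranilmanifold. If this affine action has no rank one factor in the sense of \cite{RHW}, then $\alpha$ is $\ci$-conjugate to it.
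\end{corollary}

We do not settle the Franks--Smale conjecture. The Loewner condition expresses a kind of isotropy, and it fails for many toral automorphisms, see Example \ref{rug}. However, part of our argument works with no hypothesis at all. The key to Theorem \ref{main} is that unstable holonomies are globally defined and bounded on every bounded stable set. We show that some nontrivial continuum always has this property.

\begin{theorem}\label{product}
Every Anosov diffeomorphism of a closed manifold has a continuum $K$ with more than one point, contained in a stable leaf, such that the holonomy along every unstable path starting in $K$ is defined on all of $K$, and the images have uniformly bounded diameter. In particular, the universal cover contains uncountably many unstable leaves at bounded Hausdorff distance from one another.
\end{theorem}

The proof of Theorem \ref{main} starts from the fact that an unstable holonomy, however long, is an infinitesimal isometry for $d^s$. The Loewner property turns this into a statement at a definite scale: holonomies take balls to round sets. A counting argument shows that these round sets cannot be large. It follows that holonomies are globally defined and Lipschitz, and this gives a product structure on the universal cover with polynomial bounds. Section \ref{outline} describes these steps and their sources.

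\section{Preliminaries}\label{preliminaries}

Throughout, $M$ is a closed connected Riemannian manifold and $f$ is an Anosov diffeomorphism with stable and unstable leaves $W^s(x)$ and $W^u(x)$. The leaves are diffeomorphic to Euclidean spaces. Theorems \ref{main} and \ref{product} are invariant under topological conjugacy, so by structural stability we may assume that $f$ is $\ci$.

\subsection{Anosov diffeomorphisms}\label{anosov}

We will recognize algebraic maps by the following theorem. It is due to Brin and Manning \cite{BM}, and was stated in this form by Hammerlindl \cite[Theorem 1.1]{Ha}.

\begin{theorem}\label{pgps}
Suppose that for all $x,z$ in the universal cover $\tM$ the leaves $W^u(x)$ and $W^s(z)$ meet in exactly one point, and that the Riemannian distances along the leaves from this point to $x$ and to $z$ are bounded by a fixed polynomial in the distance from $x$ to $z$. Then $f$ is algebraic.
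\end{theorem}

Since we do not assume transitivity, we need the spectral decomposition \cite{Sm,Bo}. Choose $k\geq1$ so that all basic sets of $f^k$ are mixing, and let $\cO_1,\dots,\cO_q$ be the unstable sets of those which are repellers. These sets are open, saturated by unstable leaves, invariant under $f^k$, and permuted by $f$. Their union is dense in $M$. Every unstable leaf in $\cO_i$ meets the corresponding repeller in a dense subset, and so is dense in $\cO_i$.

\subsection{The dynamical metric}

Refining a construction of Fathi \cite{Fat}, Artigue \cite{Ar} showed that there are a metric $d$ defining the topology of $M$ and constants $\lambda>1$, $\xi>0$ such that
\begin{equation}\label{selfsimilar}
\max\{d(fx,fy),\,d(f^{-1}x,f^{-1}y)\}=\lambda\, d(x,y)\quad\text{if } d(x,y)\le\xi .
\end{equation}
We may take $\xi$ as small as we like. If the forward orbits of $x$ and $y$ stay $\xi$-close, then their distance is divided by $\lambda$ at each step. Indeed, by \eqref{selfsimilar}, once it is multiplied by $\lambda$ it keeps growing until it exceeds $\xi$. Hence for $y\in W^s(x)$ the sequence $\lambda^nd(f^nx,f^ny)$ is eventually constant. Its final value $d^s(x,y)$ defines a metric on each stable leaf. We have
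$$
d^s(fx,fy)=\lambda^{-1}d^s(x,y),\qquad\text{and}\qquad d^s(x,y)=d(x,y)\ \text{ if } d^s(x,y)\le\xi .
$$
The metric $d^u$ is defined in the same way using $f^{-1}$.

By the stable manifold theorem $d^s$ is small if and only if the Riemannian distance along the leaf is small, uniformly over $M$. Applying powers of $f$ we see that each of these distances is bounded by a polynomial in the other, and that $d^s$ is comparable to the function $\lambda^{n(x,y)}$ of the introduction. Unless we say otherwise, distances and diameters in a stable leaf refer to $d^s$. We write $B(x,r)$ and $\bB(x,r)$ for the open and closed balls in $W^s(x)$. Closed balls are compact. A set is {\em $r$-separated} if its points are at distance at least $r$ from each other.

\begin{lemma}\label{geometry}
There are a constant $C_0>1$ and a function $D$ such that the following hold for all $r,t>0$ and all distinct $x,y$ in a stable leaf.
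\begin{enumerate}
\item An $r$-separated subset of $\bB(x,tr)$ has at most $D(t)$ points.
\item There is a path from $x$ to $y$ in $B(x,C_0\,d^s(x,y))$.
\item There is an unbounded path in the leaf which starts at $y$ and avoids $B(x,d^s(x,y)/C_0)$.
\item If $d^s(x,y)\le tr$, there are points $x=x_0,\dots,x_m$ in $B(x,C_0tr)$ with $m\le D(C_0t)$, $d^s(x_j,x_{j+1})=r$, and $d^s(x_m,y)\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Applying a power of $f$, we may assume that $r\in[1,\lambda]$ in (1) and that $d^s(x,y)\in[1,\lambda]$ in (2) and (3). Then (1) and (2) follow from the bounded Riemannian geometry of the leaves. For (3), take a closed Riemannian ball about $x$ of small fixed radius. It is an embedded disc which misses $y$ and contains a $d^s$-ball about $x$ of fixed radius. Every component of its complement in the leaf is unbounded.

For (4), take the path given by (2). As long as $d^s(x_j,y)>r$, let $x_{j+1}$ be the last point of the path at distance $r$ from $x_j$. These points are $r$-separated, so (1) bounds their number.
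\end{proof}

For a bounded stable set $A$, let $N(A,r)$ be the least number of sets of diameter at most $r$ needed to cover $A$. With $D_0=D(4)$ we have
\begin{equation}\label{doubling}
N(A,r)\le D_0\,N(A,2r).
\end{equation}

\subsection{Holonomies}

A priori, holonomy along a long unstable path is defined only on a small stable ball. The next lemma makes this precise.

\begin{lemma}\label{elementary}
There are $a,C>0$ such that for every $u\in W^u(x)$ the unstable holonomy $h=h_{x,u}$ from $W^s(x)$ to $W^s(u)$ is defined on the ball $B(x,a/d^u(x,u))$. On this ball it is $2$-bi-Lipschitz, it satisfies $d^u(y,hy)\le2\,d^u(x,u)$, and
\begin{equation}\label{isometry}
|d^s(hy,hy')-d^s(y,y')|\le C\,d^u(x,u)\,d^s(y,y')^2 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\tau>0$ much smaller than $\xi/\lambda$. By the local product structure there is $\tau'\in(0,\tau)$ with the following property. If $d^s(x,y)$ and $d^u(x,u)$ are at most $\tau'$, then the local unstable leaf of $y$ meets the local stable leaf of $u$ in a unique point $hy$, at distance at most $\tau$ from both.

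Take two such points $y\ne y'$. Let $b\le2\tau$ be the larger of $d^s(y,y')$ and $d^s(hy,hy')$, and let $n\ge0$ be maximal with $\lambda^nb\le\xi$. We apply $f^{-n}$ to the four points and use the triangle inequality for $d$. This gives
\begin{align*}
|d^s(hy,hy')-d^s(y,y')|&\le\lambda^{-2n}\big(d^u(y,hy)+d^u(y',hy')\big)\\
&\le(\lambda/\xi)^2\,b^2\,\big(d^u(y,hy)+d^u(y',hy')\big).
\end{align*}
The right side is at most $b/2$ by the choice of $\tau$, so $h$ is $2$-bi-Lipschitz. Exchanging the two foliations we get $d^u(y,hy)\le2\,d^u(x,u)$, and \eqref{isometry} follows. All these estimates are preserved by $f$. We set $a=\tau'^2/\lambda$ and define $h_{x,u}$ in general by conjugating with a power of $f$. By uniqueness of local intersections the result does not depend on the power.
\end{proof}

We call the maps $h_{x,u}$ {\em elementary holonomies}. By the same uniqueness there is $a_0\in(0,\min\{a,1\})$ such that, if $d^u(x,u)$ and $d^u(x,u')$ are at most $a_0/R$ and $y\in B(x,R)$, then
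\begin{equation}\label{cocycle}
h_{u,u'}\circ h_{x,u}=h_{x,u'}\quad\text{and}\quad h_{x,u}=h_{y,\,h_{x,u}(y)}\qquad\text{on } B(x,R).
\end{equation}

If $x'$ is close to $x$ in $M$, let $u$ be the intersection of the local unstable leaf of $x$ with the local stable leaf of $x'$. We call $h_{x,u}$ the {\em transfer} from $x$ to $x'$. As $d(x,x')\to0$ it is defined on larger and larger balls, $d^s(u,x')\to 0$, and its bi-Lipschitz constant on any fixed ball tends to one.

\begin{definition}
A {\em slide} is a finite composition of elementary holonomies, considered on the open subset of a stable leaf where it is defined.
\end{definition}

A slide is a homeomorphism onto an open subset of a stable leaf, and it keeps each point in its unstable leaf. Conjugating by $f$ takes slides to slides. Let $A$ be a compact subset of the domain of a slide $h$. By \eqref{isometry} there is $r_0=r_0(h,A)>0$ such that for distinct $y,y'\in A$
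\begin{equation}\label{micro}
\frac12\le\frac{d^s(hy,hy')}{d^s(y,y')}\le2\qquad\text{if one of the two distances is at most } r_0 .
\end{equation}
The point is that the constant $2$ does not depend on the length of the composition. Together with \eqref{doubling} this yields
\begin{equation}\label{count}
D_0^{-1}N(A,r)\le N(hA,r)\le D_0\,N(A,r)\qquad\text{for } r\le r_0 .
\end{equation}
For an elementary holonomy \eqref{count} holds for all $r$.

\subsection{Loewner spaces and combinatorial modulus}

Two metrics $d^s$ and $\delta$ on a set are {\em quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d^s(x,y)\le t\,d^s(x,z)$ implies $\delta(x,y)\le\eta(t)\,\delta(x,z)$.

Let $Q>1$. A locally compact metric space $(Y,\delta)$ is {\em locally $Q$-Loewner} if it carries a Borel measure $\nu$ such that the following hold for all small $t>0$, locally uniformly in $y\in Y$.
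\begin{itemize}
\item[(R)] The measure of the ball $B_\delta(y,t)$ is comparable to $t^Q$.
\item[(P)] For each $\e>0$ there are $L,c>0$ with the following property. Let $E,F\subset B_\delta(y,t)$ be disjoint continua of diameter at least $\e t$. If a Borel function $g\geq0$ has integral at least $1$ along each rectifiable path from $E$ to $F$ in $B_\delta(y,Lt)$, then $\int g^Q\,d\nu\ge c$.
\end{itemize}
Open subsets of complete Ahlfors $Q$-regular $Q$-Loewner spaces have these properties. More generally, (P) follows from (R) and a local $Q$-Poincar\'e inequality \cite[Sections 3 and 5]{HK}.

We will work with a discrete version. For each $r>0$ choose a {\em net} in each stable leaf, that is, a maximal $r$-separated subset. Fix $p\ge1$, and let $\Gamma$ be a family of paths in a leaf. A function $w\geq0$ on the net is {\em admissible} for $\Gamma$ if, for every $\gamma\in\Gamma$, the sum of $w(v)$ over the net points $v$ within distance $r$ of $\gamma$ is at least $1$. The {\em combinatorial modulus} $\Mod_r(\Gamma)$ is the infimum of $\sum w(v)^p$ over admissible $w$.

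\begin{lemma}\label{invariance}
Let $h$ be a slide, and let $\Gamma$ be a family of paths in a compact subset $A$ of its domain. Then $\Mod_r(\Gamma)\le D(5)^p\Mod_r(h\Gamma)$ for all small $r$, whatever nets are used.
\end{lemma}

\begin{proof}
For net points $v$ and $v'$ of the two leaves, write $v\sim v'$ if there is $y\in A$ with $d^s(y,v)\le r$ and $d^s(hy,v')\le r$. By \eqref{micro}, for small $r$ each point is related to at most $D(5)$ others. If $w'$ is admissible for $h\Gamma$, then $w(v)=\sum_{v'\sim v}w'(v')$ is admissible for $\Gamma$. H\"older's inequality gives $\sum w(v)^p\le D(5)^p\sum w'(v')^p$.
\end{proof}

\begin{definition}\label{clp}
The stable leaves are {\em combinatorially Loewner} if there are $p\geq1$, $\Lambda>2$, $\phi>0$, and a function $\psi$ with $\psi(t)\to0$ as $t\to\infty$, such that the following hold for all $x\in M$ and $\rho>0$.
\begin{itemize}
\item[(L1)] If $E,F\subset\bB(x,2\rho)$ are disjoint continua of diameter at least $\rho$, and $\Gamma$ is the family of paths from $E$ to $F$ in $\bB(x,\Lambda\rho)$, then $\liminf_{r\to0}\Mod_r(\Gamma)\ge\phi$.
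\item[(L2)] If $t$ is large and $\Gamma$ is the family of paths from $\bB(x,\rho)$ to the complement of $B(x,t\rho)$, then $\limsup_{r\to0}\Mod_r(\Gamma)\le\psi(t)$.
\end{itemize}
\end{definition}

The next proposition is a local version of a standard fact, compare \cite{BoKl}.

\begin{proposition}\label{analytic}
Loewner stable leaves are combinatorially Loewner with $p=Q$.
\end{proposition}

\begin{proof}
A transfer pulls a Loewner metric near $x$ back to the nearby leaves. This keeps the constants in (R) and (P) and replaces $\eta(t)$ by $\eta(4t)$. By compactness of $M$, all stable balls of some fixed radius therefore carry Loewner metrics $\delta$ with uniform constants. Powers of $f$ take nets to nets and preserve moduli, and our estimates will hold for all nets. So we may assume that the configuration in (L1) or (L2) is as small as we like.

For a point $y$ and a small radius $\rho$, put $s(y,\rho)=\delta(y,y')$, where $y'$ is some point with $d^s(y,y')=\rho$. By quasisymmetry, the sets $B(y,\rho/2)$ and $\bB(y,2\rho)$ lie between $\delta$-balls about $y$ whose radii are comparable to $s(y,\rho)$. Moreover, any subset of $\bB(y,2\rho)$ of diameter at least $\rho$ has $\delta$-diameter at least $\e\,s(y,\rho)$, where $\e>0$ depends only on $\eta$ \cite[Proposition 10.8]{He}. For a net point $v$ we write $s_v=s(v,r)$.

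To prove (L1), we apply (P) to $E$ and $F$. The paths in (P) lie in a $\delta$-ball about $x$ of radius comparable to $s(x,\rho)$, and hence in $\bB(x,\Lambda\rho)$ for a uniform $\Lambda$. Let $w$ be admissible for $\Gamma$, and put
$$
g=\sum_v\frac{w(v)}{\e s_v}\,\mathbf 1_{\bB(v,2r)},
$$
where $v$ runs over the net points within distance $r$ of $\bB(x,\Lambda\rho)$. If $4r$ is less than the distance from $E$ to $F$, a path in $\Gamma$ which meets $\bB(v,r)$ also leaves $\bB(v,2r)$. So it has $\delta$-length at least $\e s_v$ in this ball. Thus $g$ has integral at least $1$ along every rectifiable path in $\Gamma$. The balls $\bB(v,2r)$ have bounded overlap and measure comparable to $s_v^Q$. Therefore $c\le\int g^Qd\nu\le C\sum w(v)^Q$.

To prove (L2), put $t_1=\eta(1)s(x,\rho)$ and $t_2=s(x,\rho)/\eta(1/t)$. Then $\delta(x,\cdot)\le t_1$ on $\bB(x,\rho)$ and $\delta(x,\cdot)\ge t_2$ outside $B(x,t\rho)$. The ratio $T=t_2/t_1$ depends only on $t$ and tends to infinity with $t$. Truncate $\delta(x,\cdot)$ to the interval $[t_1,t_2]$, take its logarithm, and divide by $\log T$. For net points within distance $r$ of $\bB(x,t\rho)$ let $w(v)$ be the oscillation of this function on $\bB(v,r)$, and let $w=0$ at the others. Then $w$ is admissible. For small $r$ it vanishes unless $t_1/2\le\delta(x,v)\le2t_2$, and $w(v)\le Cs_v/(\delta(x,v)\log T)$. The balls $B(v,r/2)$ are disjoint, so (R) gives
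$$
\sum w(v)^Q\le\frac{C}{(\log T)^Q}\int_{t_1/4\le\delta(x,y)\le4t_2}\frac{d\nu(y)}{\delta(x,y)^Q}\le C'(\log T)^{1-Q}.
$$
This tends to zero since $Q>1$.
\end{proof}

\section{Outline of the proof of Theorem \ref{main}}\label{outline}

By Proposition \ref{analytic} it suffices to treat combinatorially Loewner stable leaves, and we assume this property in Sections \ref{round}--\ref{complete}. The obstacle to a global product structure is that a stable ball may become unbounded as it slides along a finite unstable path. The estimate \eqref{micro} does not exclude this, because the scale $r_0$ depends on the slide.

In Section \ref{round} we show that slides take balls well inside their domain to sets of bounded eccentricity. This is the modulus argument of Heinonen and Koskela \cite{HK} for passing from quasiconformality to quasisymmetry.

In Section \ref{counting} we bound the size of these round sets. Inside each $\cO_i$ all unit balls have comparable covering numbers, so by \eqref{count} the image of one of them cannot contain many others. This step replaces the transverse measure in Hiraide's proof of the Franks--Newhouse theorem \cite{Hi}. Every ball contains a ball of comparable size lying in some $\cO_i$, and roundness spreads the bound from there. The conclusion is in the spirit of results which show that certain conformal foliations are Riemannian \cite{Ta}.

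So far a slide is controlled only far from the boundary of its domain, and the domain could shrink as the path gets longer. In Section \ref{complete} we prevent this by working on a John domain, on which the local estimates add up to a convergent series, as in \cite{GM}. Holonomies are then globally defined and uniformly Lipschitz, and we verify the hypotheses of Theorem \ref{pgps}.

\section{Round holonomies}\label{round}

Let $h$ be a slide defined on $\bB(x,\rho)$. We measure the image by its outer and inner radii
$$
L(x,\rho)=\max_{y\in\bB(x,\rho)}d^s(hx,hy),\qquad
\ell(x,\rho)=d^s\big(hx,\,W^s(hx)\setminus hB(x,\rho)\big).
$$

\begin{proposition}\label{koebe}
There is $H\geq1$ such that $L(x,\rho)\le H\,\ell(x,\rho)$ for every slide $h$ defined on $\bB(x,\Lambda\rho)$.
\end{proposition}

\begin{proof}
Write $L$ and $\ell$ for the two radii and put $t=L/(C_0^2\ell)$. We may assume that $t$ is large.

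By Lemma \ref{geometry}(2) there is a path in $B(hx,C_0\ell)$ from $hx$ to the complement of the open set $hB(x,\rho)$. We stop it when it first leaves this set. Its preimage is a continuum $E\subset\bB(x,\rho)$ which contains $x$ and a point at distance $\rho$ from $x$.

Choose $y\in\bB(x,\rho)$ with $d^s(hx,hy)=L$. By Lemma \ref{geometry}(3) there is an unbounded path from $hy$ which avoids $B(hx,L/C_0)$. We stop it when it first leaves $hB(x,2\rho)$. Its preimage is a continuum $F\subset\bB(x,2\rho)$ which contains $y$ and a point at distance $2\rho$ from $x$.

Both continua have diameter at least $\rho$, and they are disjoint since $t>1$. Let $\Gamma$ be the family in (L1). Each path in $h\Gamma$ goes from $\bB(hx,C_0\ell)$ to the complement of $B(hx,tC_0\ell)$. Letting $r\to0$ in Lemma \ref{invariance} we obtain $\phi\le D(5)^p\,\psi(t)$. Since $\psi$ tends to zero, this bounds $t$.
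\end{proof}

\section{Counting argument}\label{counting}

We first bound the inner radius in the sets $\cO_i$ from Section \ref{anosov}. The next two lemmas hold for every Anosov diffeomorphism.

\begin{lemma}\label{volume}
There are $\kappa,C_1>1$ such that $\ell(x,\rho)\le C_1\rho$ whenever $B(x,\kappa\rho)$ is contained in one of the sets $\cO_i$ and $h$ is a slide defined on $\bB(x,\rho)$.
\end{lemma}

\begin{proof}
Fix $i$ and let $X=\{x\in M : B(x,2)\subset\cO_i\}$. This set is compact. Indeed, let $x_n\in X$ converge to $x$ and let $y\in B(x,2)$. For large $n$ the transfer from $x$ to $x_n$ takes $y$ into $B(x_n,2)$. Since $\cO_i$ is saturated by unstable leaves, $y\in\cO_i$.

We claim that there is a constant $C$ such that for any $x,x'\in X$
\begin{equation}\label{comparable}
N(\bB(x,1),r)\le C\,N(\bB(x',1),r)\qquad\text{for all small } r .
\end{equation}
Fix $x$ and $x'$. The unstable leaf of any point of $\bB(x,3/2)$ is dense in $\cO_i$, and so it meets $B(x',1/2)$. Hence $\bB(x,3/2)$ is covered by finitely many compact sets, each of which is taken into $B(x',1/2)$ by an elementary holonomy. By \eqref{count},
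$$
N(\bB(x,3/2),r)\le C(x,x')\,N(\bB(x',1/2),r).
$$
If $(z,z')$ is close to $(x,x')$, then transfers take $\bB(z,1)$ into $\bB(x,3/2)$ and $\bB(x',1/2)$ into $\bB(z',1)$. So \eqref{comparable} holds for $(z,z')$ with the constant $D_0^2\,C(x,x')$. The claim follows by compactness of $X\times X$.

Put $\kappa=2\lambda^k$. Conjugating by a power of $f^k$, we may assume that $\lambda^{-k}<\rho\le1$. Then $x\in X$. Write $\ell=\ell(x,\rho)$. The ball $B(hx,\ell)$ lies in $h\bB(x,\rho)$ and therefore in $\cO_i$. For each integer $j$ with $0\le j\le(\ell-2)/4$ choose $y_j\in W^s(hx)$ at distance $4j$ from $hx$. These points belong to $X$. The balls $\bB(y_j,1)$ lie in $B(hx,\ell)$ and are at distance at least $2$ from each other. For small $r$, \eqref{comparable} and \eqref{count} give
$$
\frac{\ell-2}{4C}\,N(\bB(x,1),r)\le N(h\bB(x,\rho),r)\le D_0\,N(\bB(x,1),r).
$$
Thus $\ell\le2+4CD_0$, and we can take $C_1=\lambda^k(2+4CD_0)$, with $C$ the largest of the constants for $\cO_1,\dots,\cO_q$.
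\end{proof}

\begin{lemma}\label{porous}
There is $\beta>0$ such that every ball $B(x,\rho)$ contains a point $z$ for which $B(z,\beta\rho)$ lies in one of the sets $\cO_i$.
\end{lemma}

\begin{proof}
Since $f$ permutes the $\cO_i$, it suffices to treat $\rho=1$. The union of the $\cO_i$ is dense in $M$ and saturated by unstable leaves, so it is dense in each stable leaf. Hence for each $x$ there are $z\in B(x,1/2)$ and $b>0$ such that $B(z,b)$ lies in some $\cO_i$. Let $x'$ be close to $x$, and let $z'\in B(x',1)$ be the image of $z$ under the transfer. The holonomy $h_{z',z}$ takes $B(z',b/2)$ into $B(z,b)$, so $B(z',b/2)\subset\cO_i$. We conclude by compactness of $M$.
\end{proof}

\begin{proposition}\label{lipschitz}
There are $\Lambda_1,C_2>1$ such that $L(x,\rho)\le C_2\rho$ for every slide $h$ defined on $B(x,\Lambda_1\rho)$.
\end{proposition}

\begin{proof}
Put $t=(\kappa+1)/\beta$ and $\Lambda_1=C_0t+\Lambda$. By Lemma \ref{porous} there is $z\in B(x,t\rho)$ such that $B(z,(\kappa+1)\rho)$ lies in some $\cO_i$. Lemma \ref{geometry}(4) gives points $x=x_0,\dots,x_m$ in $B(x,C_0t\rho)$ with $m\le D(C_0t)$, $d^s(x_j,x_{j+1})=\rho$, and $d^s(x_m,z)\le\rho$. If $z=x$ we take $m=0$.

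We have $B(x_m,\kappa\rho)\subset\cO_i$, so $\ell(x_m,\rho)\le C_1\rho$ by Lemma \ref{volume}. Proposition \ref{koebe} applies at each $x_j$. Since $h$ is injective and $x_{j+1}\notin B(x_j,\rho)$,
$$
\ell(x_j,\rho)\le d^s(hx_j,hx_{j+1})\le L(x_{j+1},\rho)\le H\,\ell(x_{j+1},\rho).
$$
Therefore $L(x,\rho)\le H^{m+1}C_1\rho$.
\end{proof}

\section{Complete holonomies}\label{complete}

We now find domains on which Proposition \ref{lipschitz} controls a slide up to the boundary.

\begin{proposition}\label{john}
There is $C_3\geq1$ with the following property. For all $x\in M$ and $R>0$ there is a bounded open set $\Omega\supset B(x,R)$ in $W^s(x)$ such that $h\Omega\subset\bB(hx,C_3R)$ for every slide $h$ defined on $\Omega$.
\end{proposition}

\begin{proof}
By Lemma \ref{geometry}(4) there is $n$ such that, for every $r$, two points at distance less than $\Lambda_1r$ are joined by a chain of at most $n$ steps, each shorter than $r/2$. Choose $\theta<1$ with $\theta^n\ge1/2$, and put $r_j=\theta^jR$. Let $\Omega_0=\{x\}$, let $\Omega_{j+1}$ be the open $r_j$-neighborhood of $\Omega_j$, and let $\Omega=\bigcup_j\Omega_j$. Then $B(x,R)\subset\Omega\subset B(x,R/(1-\theta))$.

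Let $y\in\Omega_j$. Since $r_{j+i}\ge r_j/2$ for $0\le i\le n$, the choice of $n$ gives
$$
B(y,\Lambda_1r_j)\subset\Omega_{j+n}\subset\Omega .
$$
If $h$ is defined on $\Omega$, Proposition \ref{lipschitz} therefore yields $L(y,r_j)\le C_2r_j$. So every point of $h\Omega_{j+1}$ is within distance $C_2r_j$ of $h\Omega_j$. Summing over $j$ proves the proposition with $C_3=C_2/(1-\theta)$.
\end{proof}

For the rest of this section we work in $\tM$. Leaves are simply connected, so they lift homeomorphically, together with their metrics and elementary holonomies.

\begin{lemma}\label{extension}
Let $A\subset W^s(x)$ contain $x$, and suppose that $\diam hA<R$ for every slide $h$ defined on $A$. Then the holonomy along any path in $W^u(x)$ from $x$ to a point $u$ is a slide defined on $A$. On $A$ it depends only on $u$, and does so continuously.
\end{lemma}

\begin{proof}
Divide the path at points $x=u_0,\dots,u_m=u$ into pieces of $d^u$-diameter at most $a_0/R$. Suppose that $h_{u_{j-1},u_j}\circ\dots\circ h_{u_0,u_1}$ is defined on $A$. By hypothesis the image lies in $B(u_j,R)$, where $h_{u_j,u_{j+1}}$ is defined. So by induction the whole composition is defined on $A$. By \eqref{cocycle} it does not change under refinement of the partition or under small deformations of the path which fix the endpoints. The lemma follows since $W^u(x)$ is simply connected.
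\end{proof}

We apply this lemma to the sets $\Omega$ of Proposition \ref{john} for all $R$. For every $u\in W^u(x)$ we obtain a holonomy $\Phi_{x,u}:W^s(x)\to W^s(u)$ defined on the whole leaf. Taking fine partitions in \eqref{cocycle} we see that
\begin{equation}\label{global}
\Phi_{u,u'}\circ\Phi_{x,u}=\Phi_{x,u'}\qquad\text{and}\qquad\Phi_{x,u}=\Phi_{y,\,\Phi_{x,u}(y)}\quad\text{for } y\in W^s(x).
\end{equation}
Proposition \ref{john} gives $d^s(u,\Phi_{x,u}(y))\le C_3\,d^s(x,y)$. By the second identity in \eqref{global} the same holds at any base point, so every $\Phi_{x,u}$ is $C_3$-Lipschitz.

The passage from complete holonomy to a product structure is classical, compare \cite{BH}.

\begin{proposition}\label{gps}
For each $x\in\tM$ the map
$$
P:W^s(x)\times W^u(x)\to\tM,\qquad P(y,u)=\Phi_{x,u}(y),
$$
is a homeomorphism which takes the two coordinate foliations to the stable and unstable foliations.
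\end{proposition}

\begin{proof}
The map $P$ is continuous. Let $z=P(y,u)$. Each point $z'$ of a Riemannian ball about $z$ of small fixed radius $\e$ can be written as $z'=h_{z,z_u}(z_s)$, where $z_s$ and $z_u$ lie in the local stable and unstable leaves of $z$ and depend continuously on $z'$. Put $y'=\Phi_{u,x}(z_s)$ and $u'=\Phi_{z,z_u}(u)$. By \eqref{global},
$$
P(y',u')=\Phi_{u,u'}(z_s)=\Phi_{z,z_u}(z_s)=z' .
$$
Thus $P$ has a continuous section through $(y,u)$ over this ball. By invariance of domain the section is open, so $P$ is a local homeomorphism. Since $\e$ does not depend on $(y,u)$, the map $P$ is a covering, and since $\tM$ is simply connected it is a homeomorphism. Finally, $y'$ depends only on $z_s$ and $u'$ only on $z_u$, so $P$ matches the foliations.
\end{proof}

\begin{proof}[End of proof of Theorem \ref{main}]
By Proposition \ref{gps} each stable leaf in $\tM$ meets each unstable leaf exactly once. It remains to prove the polynomial bounds in Theorem \ref{pgps}.

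Let $x,z\in\tM$. Choose a chain $x=z_0,\dots,z_m=z$ in which consecutive points lie on a common stable or unstable leaf, at dynamical distance at most $1$. By the local product structure we can take $m\geq1$ bounded by a linear function of the Riemannian distance from $x$ to $z$. Write $z_j=P(y_j,u_j)$. Then $u_m$ is the intersection of $W^u(x)$ and $W^s(z)$.

An unstable step does not change $y_j$, and a stable step moves it by at most $C_3$. Hence $d^s(x,y_j)\le C_3m$. Put $R=2C_3^2m$. Then
\begin{equation}\label{width}
d^s(u,P(y_j,u))<R\qquad\text{for all $j$ and all } u\in W^u(x).
\end{equation}
In particular $d^s(u_m,z)<R$, which gives the bound along the stable leaf.

A stable step does not change $u_j$. For an unstable step, join $z_j$ to $z_{j+1}$ by an unstable path of bounded Riemannian length. Its image under $f^n$ has length at most exponential in $n$. Taking $n$ of order $\log R$, we can therefore cut the path into polynomially many pieces, in terms of $R$, each of $d^u$-diameter at most $a_0/R$. Let $P(y_j,u)$ and $P(y_j,u')$ be the ends of a piece. By \eqref{width} and \eqref{global}, the elementary holonomy between these two points takes $u$ to $u'$. So $d^u(u,u')\le2a_0/R\le1$ by Lemma \ref{elementary}. Adding over all pieces and all steps, we see that the Riemannian distance from $x$ to $u_m$ in $W^u(x)$ is bounded by a polynomial in $m$.

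Theorem \ref{pgps} now shows that $f$ is algebraic. Hyperbolic automorphisms of infranilmanifolds are transitive, and hence so is $f$.
\end{proof}

\section{Product regions}\label{regions}

In this section $f$ is an arbitrary Anosov diffeomorphism, and we prove Theorem \ref{product}. Passing to a power, we may assume that $M$ is connected. The idea of stretching a continuum until it contains many continua of the original size goes back to the work of Ma\~n\'e and Kato on expansive homeomorphisms \cite{Ma,Ka}.

\begin{proof}[Proof of Theorem \ref{product}]
Let $\cK$ be the set of continua which lie in a stable leaf and have diameter exactly $\xi$. On such continua $d^s=d$, and $\cK$ is compact in the Hausdorff metric of $(M,d)$. We claim that for some $K\in\cK$ the diameters of $hK$ are bounded, where $h$ runs over all slides defined on $K$.

Suppose not, and fix $R>3\xi D_0^2$. Each $K\in\cK$ then admits a slide $h$ with $\diam hK>R$, and $h$ is defined on a compact neighborhood of $K$ in its leaf. If $K'\in\cK$ is close to $K$, a transfer takes $K'$ into this neighborhood and close to $K$. Following it by $h$ gives an image of diameter greater than $R$. By compactness, finitely many slides $h$ serve for all of $\cK$. So by \eqref{count} there is a single $r<\xi$ such that every $K\in\cK$ admits a slide $h$ with
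$$
\diam hK>R\qquad\text{and}\qquad N(hK,r)\le D_0^2\,N(K,r).
$$

Choose $K\in\cK$ which minimizes the positive integer $N(K,r)$, and take this slide $h$. Pick a point $y\in hK$ at distance greater than $R$ from some other point of $hK$. Since $hK$ is connected, it contains a point $y_j$ at distance $3\xi j$ from $y$ for each integer $0\le j\le R/(3\xi)$. A point of a continuum lies in subcontinua of every smaller diameter, so $y_j$ lies in some $K_j\in\cK$ contained in $hK$. The sets $K_j$ are at distance at least $\xi>r$ from each other. Therefore
$$
\frac{R}{3\xi}\,N(K,r)\le\sum_jN(K_j,r)\le N(hK,r)\le D_0^2\,N(K,r).
$$
This contradicts the choice of $R$ and proves the claim.

Lemma \ref{extension} did not use the Loewner property. Applied to a lift of $K$ with any base point, it gives the first assertion of the theorem. It also shows that for $x,y\in K$ every point of $W^u(x)$ is within bounded distance of $W^u(y)$ in $\tM$. Finally, $K$ is uncountable and each unstable leaf meets it in a countable set.
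\end{proof}

\section{Carnot structures and examples}\label{examples}

We now deduce the corollaries from Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{onepiece}]
All unstable leaves of a transitive Anosov diffeomorphism of a connected manifold are dense. So for each $x$ an elementary holonomy takes a stable neighborhood of $x$ into the given open set. This holonomy is bi-Lipschitz, and hence $f$ has Loewner stable leaves.
\end{proof}

\begin{proof}[Proof of Corollary \ref{carnot}]
If $\dim E^s=1$ this is the Franks--Newhouse theorem, so we assume $\dim E^s\geq2$. Let $\delta$ be the Carnot--Carath\'eodory metric of $\cH$ on the stable leaves, and let $Q\geq2$ be its homogeneous dimension. The ball-box theorem \cite{NSW} gives (R), and Jerison's Poincar\'e inequality \cite{Je} then gives (P). The constants in the ball-box theorem are uniform over $M$, since the derivatives of $\cH$ along the leaves are continuous. So $\delta$ is small, or bounded, if and only if $d^s$ is, uniformly over $M$. It remains to show that the two metrics are locally quasisymmetric.

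Put $J_n(z)=|\det Df^n|_{\cH_z}|^{1/\dim\cH}$. By hypothesis $Df^n$ multiplies the length of each vector in $\cH_z$ by a factor comparable to $J_n(z)$. Choose $R_0$ so that $\bB(z,\lambda)\subset B_\delta(z,R_0)$ for all $z$. The function $\log J_1$ is Lipschitz along stable leaves, and these contract exponentially. Hence $J_n$ is comparable to $J_n(z)$ on $B_\delta(z,R_0)$, uniformly in $n\ge0$. Comparing lengths of horizontal paths in this ball, we find that
\begin{equation}\label{distortion}
C^{-1}J_n(z)\,\delta(z,z')\le\delta(f^nz,f^nz')\le CJ_n(z)\,\delta(z,z')\quad\text{for } z'\in\bB(z,\lambda).
\end{equation}

Let $x,y,y'$ be distinct points of a stable set of diameter at most $1$, with $d^s(x,y)\le t\,d^s(x,y')$. Apply $f^{-n}$, with $n\geq0$ chosen so that the larger of these two distances falls in $[1,\lambda]$. By \eqref{distortion} this changes the ratio $\delta(x,y)/\delta(x,y')$ by a bounded factor. Afterwards we have $d^s(x,y)\le\lambda\min\{t,1\}$ and $d^s(x,y')\ge\min\{1,1/t\}$. So the ratio is bounded by a function of $t$ which tends to zero with $t$.
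\end{proof}

\begin{proof}[Proof of Corollary \ref{higherrank}]
Theorem \ref{main} conjugates the Anosov element to an automorphism of an infranilmanifold. Homeomorphisms which commute with a hyperbolic automorphism are affine, so the same conjugacy makes the whole action affine, see \cite{W,RHW}. The main theorem of \cite{RHW}, which allows an exotic smooth structure, states that a $\ci$ action with an Anosov element is $\ci$-conjugate to its linearization if the latter has no rank one factor.
\end{proof}

We finish with two examples which show the scope of the hypothesis.

\begin{example}\label{carnotexample}
Let $G$ be a Carnot group of dimension at least two and of step $m$, whose graded Lie algebra is defined over $\Q$. Denote its dilations by $\Delta_t$. The two real embeddings of $\Z[\sqrt2]$ define a lattice in $G\times G$. For $t=3+2\sqrt2$, a power of $\Delta_{1/t}\times\Delta_t$ preserves this lattice and induces an Anosov automorphism. Its stable leaves are copies of $G$, and the dynamical metric is quasisymmetric to the Carnot--Carath\'eodory metric. So this automorphism has Loewner stable leaves, and so does every Anosov diffeomorphism conjugate to it. The two ratios in the Brin--Manning condition add up to $2/m$, so the automorphism is not pinched unless $G$ is abelian.
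\end{example}

\begin{example}\label{rug}
Take an automorphism of the $3$-torus with two stable eigenvalues of different moduli. The dynamical metric is quasisymmetric to $|x-x'|+|y-y'|^{b}$ on $\R^2$, with $0<b<1$. This plane is not quasisymmetric to a Loewner space. It also has shears $(x,y)\mapsto(x+g(y),y)$, with $g$ smooth, which are infinitesimal isometries and distort balls by arbitrarily large amounts. Hence Proposition \ref{koebe} cannot be deduced from \eqref{micro} alone, and the general conjecture needs a further idea to control such shears.
\end{example}

\end{document}
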